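\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{The critical point of long-range percolation on a group, up to a universal constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider long-range percolation on a countably infinite group with an arbitrary symmetric summable kernel. We determine the critical point up to a factor that depends neither on the group nor on the kernel. In particular, we obtain a necessary and sufficient condition for the existence of a phase transition. The answer is the larger of two deterministic quantities, one defined by the isoperimetric profile and one by the growth of balls in invariant metrics. Neither can be omitted. We also prove the corresponding statement for the Ising and Potts models.
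\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Gamma$ be a countably infinite group with identity $o$. It need not be finitely generated. A \emph{kernel} is a function $J:\Gamma\to[0,\infty)$ with $J(g)=J(g^{-1})$ and $\sum_gJ(g)<\infty$. For $x\ne y$ we give the edge $\{x,y\}$ the weight $J(x^{-1}y)$ and declare it open with probability $1-e^{-\beta J(x^{-1}y)}$, independently for different edges. Let $\theta(\beta)$ be the probability that the open cluster of $o$ is infinite, and let
\[
\beta_c(J)=\inf\{\beta:\theta(\beta)>0\}\in(0,\infty].
\]

The first question about this model is whether it has a phase transition, that is, whether $\beta_c(J)<\infty$. For finitely supported kernels, this is the non-triviality problem of Benjamini and Schramm \cite{BS}, solved in \cite{DGRSY}. For $\Gamma=\Z$ and the Ising model, it goes back to Kac and Thompson \cite{KT} and Dyson \cite{Dyson}. In this paper we answer the question for every group and every kernel, and we determine the order of magnitude of $\beta_c(J)$.

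We need two definitions. A \emph{length function} is a map $w:\Gamma\to[0,\infty)$ with $w(o)=0$, $w(g^{-1})=w(g)$ and $w(gh)\le w(g)+w(h)$. Put
\[
V_w(r)=|\{g:w(g)\le r\}|,\qquad I(w)=\int_0^\infty\frac{dr}{V_w(r)},\qquad E_J(w)=\sum_gJ(g)w(g),
\]
with $1/\infty=0$. The first quantity is
\[
\Xi_1(J)=\inf\{b>0:\ I(w)\le bE_J(w)\text{ for every length function }w\}.
\]
If $r_k(w)$ denotes the Lebesgue measure of $\{r\ge0:V_w(r)\le2^k\}$, then Tonelli's theorem gives
\begin{equation}\label{eq:radii}
I(w)\le\sum_{k\ge0}2^{-k}r_k(w)\le2I(w).
\end{equation}

For a finite set $A$, let $\partial A$ be the set of edges with exactly one endpoint in $A$, and let $J(\partial A)$ be its total weight. The function
\[
d_A(g)=|\{x\in A:xg\notin A\}|=\tfrac12|Ag\,\triangle\,A|
\]
is a length function, and $J(\partial A)=E_J(d_A)$. The second quantity is
\[
\Xi_2(J)=\inf\Big\{b>0:\ \sum_{k\ge0}e^{-b\psi_k}\le\tfrac12\Big\},\qquad\text{where }\ \psi_k=\inf_{2^k\le|A|<2^{k+1}}J(\partial A).
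\]
We use the convention $\inf\emptyset=\infty$ and write $\Xi(J)=\max\{\Xi_1(J),\Xi_2(J)\}$.

\subsection{Main results}

\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that, for every countably infinite group $\Gamma$ and every kernel $J$ on $\Gamma$,
\[
C^{-1}\,\Xi(J)\le\beta_c(J)\le C\,\Xi(J).
\]
In particular, there is a phase transition if and only if both $\Xi_1(J)$ and $\Xi_2(J)$ are finite.
\end{theorem}

The constant given by the proof is extremely large. Both $\Xi_1$ and $\Xi_2$ depend on $J$ only through $E_J$, and they do so monotonically. This gives a comparison principle.

\begin{corollary}
If $E_J(w)\le E_{J'}(w)$ for all length functions $w$, then $\beta_c(J')\le C^2\beta_c(J)$.
\end{corollary}

For instance, if $J$ has total mass $1$, then its convolution powers satisfy $\beta_c(J)\le C^2n\,\beta_c(J^{*n})$.

Theorem \ref{thm:main} rests on the next two results. The first is a sufficient condition for percolation that requires no symmetry. It asks that the weights can be divided among ranges of volumes so that each range is expanded by its own share.

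\begin{theorem}\label{thm:suff}
Let $V$ be a countably infinite set with edge weights $\lambda_e\ge0$ such that $\sum_{e\ni x}\lambda_e<\infty$ for all $x\in V$. Open each edge $e$ independently with probability $1-e^{-\lambda_e}$. Let $0=k_0<k_1<\cdots$ be integers whose gaps $\ell_i=k_{i+1}-k_i$ satisfy $\sum_ie^{-\ell_i}\le1$. Suppose that there are nonnegative edge weights $\lambda^0,\lambda^1,\ldots$ with $\sum_i\lambda^i\le\lambda$ and
\begin{equation}\label{eq:share}
\lambda^i(\partial A)\ge300\,\ell_i\qquad\text{whenever }2^{k_i}\le|A|<2^{k_{i+1}}.
\end{equation}
Then each vertex lies in an infinite cluster with probability at least $1-e^{-75}$.
\end{theorem}

The second is a necessary condition, whose proof uses the group structure.

\begin{theorem}\label{thm:nec}
There is a universal constant $C_0$ such that $\theta(\beta)\ge\frac12$ implies $I(w)\le C_0\beta E_J(w)$ for every length function $w$.
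\end{theorem}

On $\Z$, the kernel $J(x)=x^{-2}$ has $\psi_k=O(k)$ and $\beta_c<\infty$ \cite{NS}. One might therefore hope that a logarithmic isoperimetric inequality suffices on every group. The first example below shows that it does not.

\begin{remark}\label{rem:examples}
Let $H$ be the direct sum of countably many copies of $\Z/2\Z$, with standard generators $\sigma_1,\sigma_2,\ldots$, and let $H_j=\langle\sigma_1,\ldots,\sigma_j\rangle$.
\begin{enumerate}
\item[(a)] Let $L_1\ge2$ and $L_{j+1}\ge2L_j$. On $\Z\times H$, let $J(\pm1,0)=1$, $J(0,\sigma_j)=1/L_j$, and $J=0$ elsewhere. Then $\beta_c<\infty$ if and only if $\sum_j2^{-j}\log L_j<\infty$. For $L_j=2^j\exp(2^j/j)$ one has $\psi_k/k\to\infty$ and $\Xi_2<\infty$, but $\beta_c=\infty$.
\item[(b)] On $H$, the kernel $J=\sum_{k\ge1}4^{-k}\one_{H_k}$ has $\Xi_1\le4$, but $\beta_c=\infty$.
\end{enumerate}
\end{remark}

\begin{proof}
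(a) The numbers $\rho_j=2^{-j}L_j\ge1$ are non-decreasing. The length function $w(n,\xi)=\max\{|n|,\max_{j:\xi_j=1}\rho_j\}$ has $E_J(w)=3$, and $V_w(r)\le3r2^j$ for $\rho_j\le r<\rho_{j+1}$. Hence
\[
3I(w)\ge\sum_{j\ge1}2^{-j}\log(\rho_{j+1}/\rho_j)=\sum_{j\ge2}2^{-j}\log(\rho_j/\rho_1).
\]
If $\sum_j2^{-j}\log L_j=\infty$, then $\Xi_1=\infty$ and so $\beta_c=\infty$.

Next, $|A|\ge2^jL_j$ implies $J(\partial A)\ge2^j$. This is clear if $A$ meets at least $2^{j-1}$ cosets of $\Z$. Otherwise $A$ fills at most half of each coset of $H_j$, and the edge-isoperimetric inequality for the cube gives $\sum_{i\le j}d_A(\sigma_i)\ge|A|$. Also, $J(\partial A)\ge2$ for every nonempty $A$. If the series converges, Theorem \ref{thm:suff} therefore applies to a multiple of $J$, with $k_i=\lceil\log_2L_i\rceil+i^2$ for $i\ge1$ and $\lambda^i=300\,\ell_i2^{-i}J$. The same isoperimetric bounds give the last assertion.

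(b) We have $J(\partial H_k)\le1$, so $\Xi_2=\infty$. For any length function $w$, at least $2^k$ elements of $H_{k+1}$ have $w\ge r_k(w)$. Thus $E_J(w)\ge\frac14\sum_k2^{-k}r_k(w)\ge\frac14I(w)$.
\end{proof}

\subsection{Related work}

Duminil-Copin, Goswami, Raoufi, Severo and Yadin \cite{DGRSY} proved that $p_c<1$ on locally finite transitive graphs of superlinear growth. So $\beta_c(J)<\infty$ whenever finitely many elements of the support of $J$ generate a group of superlinear growth. Easo, Severo and Tassion \cite{EST} gave another proof, in which cutsets are counted by constructing a random one.

The closest earlier result is due to Hartarsky, Severo and Teixeira \cite{HST}. It holds on all weighted graphs, and in our notation it gives $\beta_c\le C\sum_k\psi_k^{-1}$. This bound is infinite for $J(x)=x^{-2}$ on $\Z$. By Remark \ref{rem:examples}(a), no condition that is monotone in the isoperimetric profile can be both necessary and sufficient. Our proof of Theorem \ref{thm:suff} takes two ideas from \cite{HST}. One is to work with a closed cut of minimal weight. The other is to run Karger's contraction algorithm \cite{Karger} on the smallest part first, a rule that \cite{HST} credits to earlier AI-generated work. What we add is the use of different weights at different volumes, and a way to pay for the steps at which these weights fail.

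On $\Z$, the borderline decay $x^{-2}$ was treated in \cite{FS,NS,AN}. Wang, Li, Chen and Yao \cite{WLCY} recently gave a logarithmic criterion for order in Ising chains with arbitrary summable couplings. Hierarchical kernels on locally finite groups were studied in \cite{Dyson,KMT,DG}. Answering a question of Georgakopoulos and Haslegrave \cite{GH}, Xiang and Zou \cite{XZ} showed that every countably infinite group carries some kernel with a phase transition. Theorem \ref{thm:main} identifies all such kernels. We are not aware of an earlier characterization, or of a two-sided estimate of $\beta_c$, valid on general groups.

\paragraph*{Outline of the paper}
Section \ref{sec:geo} contains two deterministic lemmas about groups. In Section \ref{sec:deduce} we reduce Theorem \ref{thm:main} to its four ingredients. Theorem \ref{thm:suff} is proved in Section \ref{sec:suff}, by showing that a closed cut can be guessed from part of the open edges. The bound on $\Xi_2$ is a second moment argument, given in Section \ref{sec:second}. In Section \ref{sec:nec} we prove Theorem \ref{thm:nec}. At the scales that dominate $I(w)$, the short edges organize the group into lines. A cut can be moved along each line separately, and we add up the resulting gains in probability over all scales. In Section \ref{sec:split} we use linear programming duality to split a kernel with $\Xi<\infty$ as Theorem \ref{thm:suff} requires. Section \ref{sec:potts} treats the Potts model.

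\subsection{Open problems}

Our proof shows that on groups the hypothesis of Theorem \ref{thm:suff} is also necessary for percolation, up to a constant factor. We expect that transitivity is enough for this.

\begin{conjecture}
There is a constant $C$ such that, if $\lambda$ is a summable vertex-transitive family of weights that percolates, then $C\lambda$ satisfies the hypothesis of Theorem \ref{thm:suff}.
\end{conjecture}

It would also be interesting to prove Theorem \ref{thm:nec} with a constant of moderate size.

\section{Balls and cuts in groups}\label{sec:geo}

Throughout this section, $S\subset\Gamma$ is a finite symmetric set containing $o$, and $\dist$ is the left-invariant word metric that it defines on $\langle S\rangle$.

\subsection{Balls of linear growth}

The next lemma says that a large ball of linear volume looks locally like a ball in a group acting properly on the line. Related structure theorems are proved in \cite{WvdD,BT}. We give a direct proof of the form that we need.

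\begin{lemma}\label{lem:line}
Let $Q\ge1000$ be an integer, and let $R$ be an even integer that is sufficiently large in terms of $Q$ alone. Suppose that $|S^R|\le2R|S|$ and $S^R\ne\langle S\rangle$. Then the following hold.
\begin{enumerate}
\item[(i)] $|S^n|\le2(2n+1)|S|$ whenever $2n+1\le R$.
\item[(ii)] There are an infinite group $G$, a finite symmetric generating set $\tilde S\ni o$ of $G$, and a homomorphism $p:G\to\Gamma$ that maps $\tilde S$ onto $S$ and is injective on $\tilde S^Q$. Moreover, $G$ acts on $\R$ by isometries, and the map $F(x)=x\cdot0$ is proper: bounded sets have finite preimages.
\end{enumerate}
\end{lemma}

\begin{proof}
There is a geodesic $(x_i)_{|i|\le R/2}$ with $x_0=o$. Along it we can centre at least $R/(2n+1)$ disjoint balls of radius $n$, all contained in $S^R$. This proves (i).

\emph{A rough coordinate.} Let $L>4Q$ be an odd multiple of $3$, and define $\varrho_q$ by $2\varrho_q+1=L^q$. The ratio $|S^{\varrho_q}|/L^q$ is at least $|S|/3$ for $q=1$, by packing balls of radius $1$ along the geodesic. By (i), it is at most $2|S|$ as long as $L^q\le R$. If $R$ is large, there is therefore a $q\ge1$ with $L^{q+1}\le R$ and
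\[
|S^{\varrho_{q+1}}|<(L+1)|S^{\varrho_q}|.
\]
Put $r=\varrho_q$ and $n=Qr$. The ball $S^{\varrho_{q+1}}$ contains $L$ disjoint balls of radius $r$ centred on the geodesic, and it has no room for another. So every $z\in S^{4n}$ is within distance $2r$ of the geodesic. Let $\varphi(z)$ be the index of a closest vertex of the geodesic. Then $\varphi(x_i)=i$ and
\begin{equation}\label{eq:rough}
\big|\,|\varphi(x)-\varphi(y)|-\dist(x,y)\,\big|\le4r\qquad(x,y\in S^{4n}).
\end{equation}

Let $\gamma\in S^n$, and let $x_*$ maximize $\varphi$ on $S^{3n}$, with value $t\ge3n$. Choose the sign $\eps(\gamma)$ so that $\varphi'(x)=\eps(\gamma)(\varphi(\gamma x)-\varphi(\gamma))$ is positive at $x_*$. Both $\varphi$ and $\varphi'$ vanish at $o$, and by \eqref{eq:rough} their absolute increments differ by at most $8r$. We claim that $|\varphi'-\varphi|\le16r$ on $S^{3n}$. If $\varphi'(x)\le\varphi'(x_*)$, this follows by comparing the increments from $o$ to $x_*$ and from $x$ to $x_*$. Otherwise
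\[
2t-\varphi(x)-16r\le\varphi'(x)\le|\varphi(x)|+8r.
\]
This forces $\varphi(x)\ge0$, and the claim follows because $\varphi(x)\le t$.

Define $\sigma(x,y)=\operatorname{sgn}(\varphi(x)-\varphi(y))\,\one\{\dist(x,y)>36r\}$. The claim and \eqref{eq:rough} give
\begin{equation}\label{eq:sign}
\sigma(\gamma x,\gamma y)=\eps(\gamma)\sigma(x,y)\qquad(\gamma\in S^n,\ x,y\in S^{3n}).
\end{equation}
In particular, $\eps(\gamma\gamma')=\eps(\gamma)\eps(\gamma')$ whenever $\gamma,\gamma',\gamma\gamma'\in S^n$.

\emph{An exact coordinate.} For $x\in S^n$, put
\[
F(x)=\sum_{y\in S^{4n}}\big(\sigma(x,y)-\sigma(o,y)\big).
\]
If $y\notin S^{2n}$, then $\sigma(x,y)$ does not depend on $x\in S^n$. For $\gamma,x,\gamma x\in S^n$ we may therefore compute $F(\gamma x)-F(\gamma)$ by summing over $y\in\gamma S^{3n}$ only. By \eqref{eq:sign},
\[
F(\gamma x)=F(\gamma)+\eps(\gamma)F(x).
\]
So the isometries $h(x):z\mapsto F(x)+\eps(x)z$ satisfy $h(\gamma x)=h(\gamma)h(x)$ for such $\gamma$ and $x$. If $\varphi(x)>80r$, then $\sigma(x,y)=1$ whenever $\sigma(o,y)\ge0$, and hence $F(x)\ge1$. Likewise, $\varphi(x)<-80r$ implies $F(x)\le-1$.

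\emph{The group.} Let $G\le\Gamma\times\operatorname{Isom}(\R)$ be generated by $\tilde S=\{(g,h(g)):g\in S\}$. Let $p$ be the first projection, and let $G$ act through the second. By induction, $\tilde S^n=\{(x,h(x)):x\in S^n\}$. Thus $p$ is injective and preserves word length on $\tilde S^n$, and we identify this set with $S^n$. The function $x\mapsto x\cdot0$ extends $F$ to $G$.

Suppose that $u$ and $u'$ have word length $100r$ and are at distance $200r$. By \eqref{eq:rough}, one of $F(u),F(u')$ is at least $1$ and the other is at most $-1$. The same then holds for $F(xu)-F(x)$ and $F(xu')-F(x)$, for every $x\in G$. Taking $u,u'=x_{\pm100r}$ shows that $F$ has no maximum, so $G$ is infinite. Furthermore, along any geodesic of $G$, the values of $F$ at every $(100r)$-th vertex form a monotone sequence with increments of size at least $1$. Hence $F$ is proper.
\end{proof}

\subsection{Almost invariant sets}

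We will use the averaging bound of Coulhon and Saloff-Coste \cite{CSC}: for finite sets $B,T\subset\Gamma$ with $|T|\ge2|B|$,
\begin{equation}\label{eq:csc}
\frac1{|T|}\sum_{g\in T}d_B(g)\ge\frac{|B|}2.
\end{equation}
It holds because, for each $x\in B$, at most $|B|$ of the points $xg$ lie in $B$.

For a finite set $B$, let $B^*$ be the union of the left cosets of $\langle S\rangle$ that have more than half of their elements in $B$. If $\langle S\rangle$ is infinite, then $B^*=\emptyset$.

\begin{lemma}\label{lem:invariant}
For every $n$ there is a probability measure $\nu$ on $S$ such that all $B\subset\Gamma$ with $|B|\le n$ satisfy
\[
\sum_g\nu(g)d_B(g)\ge\frac1{144}\min\{|B\triangle B^*|,|S|\}.
\]
\end{lemma}

\begin{proof}
Let $H=\langle S\rangle$, which we may assume to be nontrivial. For $g\in H$, the quantity $d_B(g)$ is additive over left cosets of $H$. It is unchanged by left translation and by complementation within a finite coset. So it suffices to treat $B\subset H$ with $|B|\le\min\{n,|H|/2\}$.

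Let $D$ be the diameter of $H$ if $H$ is finite, and let $D=24n$ otherwise. Fix a geodesic $x_0,\ldots,x_D$ with steps $g_q=x_{q-1}^{-1}x_q$. Let $\nu_1$ be uniform on $S$, and let $\nu_2$ be the law of a uniformly chosen step $g_q$. If $H$ is finite, write each element of $H$ as a product of exactly $D$ elements of $S$, and let $\nu_3$ be the law of a uniform letter of a uniform element. If $H$ is infinite, let $\nu_3=\nu_1$. Put $\nu=\frac13(\nu_1+\nu_2+\nu_3)$ and $m_i=\sum_g\nu_i(g)d_B(g)$.

If $|B|\le|S|/2$, then $m_1\ge|B|/2$ by \eqref{eq:csc}. If $|B|>D|S|/24$, then $H$ is finite, and \eqref{eq:csc} with $T=H$ gives $m_3\ge|B|/(2D)\ge|S|/48$.

In the remaining case, let $\ell=3\lceil2|B|/|S|\rceil$, so that $\ell\le12|B|/|S|\le D/2$. For $0\le a\le D-\ell$, the sets $x_a^{-1}x_{a+3q}S$ with $0\le q<\ell/3$ are disjoint. Applying \eqref{eq:csc} to their union and using subadditivity, we get
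\[
\frac{|B|}2\le m_1+\sum_{q=a+1}^{a+\ell}d_B(g_q).
\]
Averaging over $a$ gives $|B|/2\le m_1+2\ell m_2$. Hence $m_1+m_2\ge|B|/(4\ell)\ge|S|/48$.
\end{proof}

\section{Proofs of the theorems}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:deduce}

In addition to Theorems \ref{thm:suff} and \ref{thm:nec}, we need the following two propositions.

\begin{proposition}\label{prop:second}
If $\theta(\beta)\ge\frac12$, then $\Xi_2(J)\le70\beta$.
\end{proposition}

\begin{proposition}\label{prop:split}
There is a universal constant $C_1$ such that, if $\Xi(J)<1$, then the weights $\lambda=300\,C_1J$ satisfy the hypothesis of Theorem \ref{thm:suff}.
\end{proposition}

We also use the mean-field bound of Duminil-Copin and Tassion \cite[Theorem 1.1]{DCT}:
\begin{equation}\label{eq:mf}
\theta(\beta)\ge1-\beta_c/\beta\qquad\text{for }\beta>\beta_c.
\end{equation}
It is stated there for summable invariant couplings on the vertex set of a locally finite transitive graph. That graph plays no role in the proof of \eqref{eq:mf}, which we recall. For $\beta>\beta_c$, the BK inequality forces
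\[
\sum_{x\in A,\,y\notin A}\beta J(x^{-1}y)\,\p(o\leftrightarrow x\text{ in }A)\ge1
\]
for every finite $A\ni o$. Russo's formula then gives $f'\ge(1-f)/\beta$ for $f(\beta)=\p(o\leftrightarrow\Gamma\setminus\Lambda)$ and every finite $\Lambda\ni o$. Integrating and letting $\Lambda\uparrow\Gamma$ gives \eqref{eq:mf}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\beta_c<\infty$, then $\theta(2\beta_c)\ge\frac12$ by \eqref{eq:mf}. Theorem \ref{thm:nec} and Proposition \ref{prop:second} give $\Xi(J)\le2\max\{C_0,70\}\beta_c$. Conversely, let $b>\Xi(J)$. Then $\Xi(bJ)=\Xi(J)/b<1$, so Proposition \ref{prop:split} and Theorem \ref{thm:suff} give $\beta_c(J)\le300\,C_1b$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:suff}: Guessing a closed cut}\label{sec:suff}

Fix a vertex $o$ and a finite set $\Lambda\ni o$. A \emph{cut} is a set $A$ with $o\in A\subset\Lambda$. It is \emph{closed} if all edges of $\partial A$ are closed. It suffices to show that a closed cut exists with probability at most $e^{-75}$.

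A set has \emph{class} $k$ if its size lies in $[2^k,2^{k+1})$, and it lies in \emph{block} $i$ if $k_i\le k<k_{i+1}$. For such $k$ and $i$, put
\[
\eps_k=e^{-\ell_i}/\ell_i,\qquad\kappa^k=\lambda^i/\ell_i+\eps_k\lambda.
\]
Then $\sum_k\eps_k\le1$ and $\sum_k\kappa^k\le2\lambda$. Given the configuration $\omega$, each open edge receives the \emph{mark} $(k,x)$ with probability $\eps_k/4$, for each $k\ge0$ and each of its two endpoints $x$. All marks are assigned independently.

\emph{The algorithm.} Start with the partition of $V$ into $V\setminus\Lambda$ and the singletons of $\Lambda$. The part containing $o$ and the part containing $V\setminus\Lambda$ are called \emph{terminal}. As long as there is another part, select a smallest non-terminal part $B$, breaking ties by a fixed rule. Let $k$ be its class.
\begin{itemize}
\item If some edge of $\partial B$ has a mark $(k,x)$ with $x\in B$, choose the first such edge in a fixed enumeration.
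\item Otherwise, choose an edge of $\partial B$ at random, with probability proportional to $\kappa^k$.
\end{itemize}
Merge $B$ with the part at the other end of the chosen edge. At the end, let $\hat A$ be the part containing $o$. Note that $\hat A$ depends on $\omega$ only through the marks.

A selected part is merged with a terminal part or with a part that is at least as large. Hence each vertex lies in at most one selected part of each class. In particular, no mark is examined twice.

\begin{claim}\label{claim:guess}
Let $A$ be a closed cut of $\omega$ for which $\lambda(\partial A)$ is minimal. Then $\p(\hat A=A\mid\omega)\ge e^{-\lambda(\partial A)/4}$.
\end{claim}

\begin{proof}
Write $\pi=\partial A$, and call a step \emph{safe} if the chosen edge is not in $\pi$. If all steps are safe, then $\hat A=A$. Consider any run consisting of safe steps. For a part $B$ selected in this run, let $p_B$ be the conditional probability, given $\omega$ and the past, that its step is safe. It suffices to prove that $\sum_B\log(1/p_B)\le\lambda(\pi)/4$ for every such run.

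Let $B$ have class $k$ and lie in block $i$. Marked edges are open, so they are not in $\pi$. Therefore
\begin{equation}\label{eq:safe}
p_B\ge\kappa^k(\partial B\setminus\pi)/\kappa^k(\partial B).
\end{equation}
Call $B$ \emph{stuck} if $\lambda^i(\partial B\setminus\pi)<100\,\ell_i$. If $B$ is not stuck, then \eqref{eq:safe} gives $\log(1/p_B)\le\kappa^k(\partial B\cap\pi)/100$. An edge lies in the boundary of at most two selected parts of each class. So the parts that are not stuck contribute at most $\frac2{100}\sum_k\kappa^k(\pi)\le\frac1{25}\lambda(\pi)$.

Every selected part satisfies $p_B\ge\eps_k/4$. If $\partial B$ contains an open edge, this follows from the marking. Otherwise $A\triangle B$ is a closed cut with boundary $\pi\triangle\partial B$. Minimality gives $\lambda(\partial B\setminus\pi)\ge\frac12\lambda(\partial B)$, and the bound follows from \eqref{eq:safe} and $\eps_k\lambda\le\kappa^k\le2\lambda$. Thus each stuck part in block $i$ contributes at most $\ell_i+\log(4\ell_i)\le3\ell_i$.

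It remains to count the stuck parts in block $i$. Any two of them are nested or disjoint, so they form a forest under inclusion. If $B$ is a leaf, put $D_B=B$. If $B$ has exactly one child $B'$, put $D_B=B\setminus B'$. In the latter case $B'$ was merged with a part at least as large, so $D_B$ also lies in block $i$, and $\partial D_B\subset\partial B\cup\partial B'$. In both cases $\lambda^i(\partial D_B\setminus\pi)<200\,\ell_i$, and \eqref{eq:share} yields
\[
\lambda^i(\partial D_B\cap\pi)\ge100\,\ell_i.
\]
The sets $D_B$ are pairwise disjoint, so there are at most $\lambda^i(\pi)/(50\ell_i)$ of them. The number of nodes with two or more children is at most the number of leaves. So block $i$ has at most $\lambda^i(\pi)/(25\ell_i)$ stuck parts, and all stuck parts together contribute at most $\frac3{25}\lambda(\pi)$. Since $\frac4{25}<\frac14$, the claim follows.
\end{proof}

An open edge has no mark with probability at least $\frac12$. Given the marks, the edges are therefore independent, and $e$ is closed with probability at most $2e^{-\lambda_e}/(1+e^{-\lambda_e})\le e^{-\lambda_e/2}$. When a closed cut exists, let $A(\omega)$ be one of minimal weight, chosen by a fixed rule. By Claim \ref{claim:guess}, every cut $A$ satisfies
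\[
e^{-\lambda(\partial A)/4}\,\p(A(\omega)=A)\le\p(\hat A=A,\ A\text{ is closed})\le e^{-\lambda(\partial A)/2}\,\p(\hat A=A).
\]
Since $\lambda(\partial A)\ge300$, we get $\p(A(\omega)=A)\le e^{-75}\,\p(\hat A=A)$. Summing over $A$ proves Theorem \ref{thm:suff}. \qed

\subsection{Proof of Proposition \ref{prop:second}: The overlap of two cuts}\label{sec:second}

We apply the second moment method to a weighted count of closed cuts. The second moment is governed by the weight of the edges that two cuts share. See \cite[Proposition 3.1]{Baeumler} for the corresponding computation for open paths.

Fix $t>0$ and a nonempty finite set $K\subset\{k:\psi_k<t\}$. For $k\in K$, choose a set $A_k$ of class $k$ with $J(\partial A_k)<t$, and let $q_k=e^{-\beta J(\partial A_k)}$. Define
\[
Z_k=\frac1{|A_k|}\sum_{x\in A_k}\one\{\partial(x^{-1}A_k)\text{ is closed}\},\qquad Z=\sum_{k\in K}Z_k.
\]
Then $\mathbb EZ=\sum_kq_k\ge|K|e^{-\beta t}$, and $Z=0$ if the cluster of $o$ is infinite.

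Let $k\le l$, and let $\pi,\pi'$ be the boundaries of left translates of $A_k$ and $A_l$. The covariance of the events that they are closed equals
\[
\p(\pi\cup\pi'\text{ is closed})\big(1-e^{-\beta J(\pi\cap\pi')}\big)\le q_l\,\beta J(\pi\cap\pi').
\]
An edge $\{x,xg\}$ lies in $\partial(\gamma A_l)$ for exactly $2d_{A_l}(g)$ elements $\gamma\in\Gamma$. Hence
\[
\sum_{\gamma\in\Gamma}J\big(\pi\cap\partial(\gamma A_l)\big)\le2|A_k|J(\partial A_l)\le2t|A_k|.
\]
It follows that $\operatorname{Cov}(Z_k,Z_l)\le4\beta t\,2^{k-l}q_l$, and so $\operatorname{Var}Z\le16\beta t\,\mathbb EZ$. Chebyshev's inequality gives $\frac12\le\theta(\beta)\le16\beta t/\mathbb EZ$. Thus $|\{k:\psi_k<t\}|\le32\beta te^{\beta t}$ for all $t>0$. With $b=70\beta$, we conclude that
\[
\sum_ke^{-b\psi_k}=\int_0^\infty be^{-bt}|\{k:\psi_k<t\}|\,dt\le\frac{32\beta b}{(b-\beta)^2}<\frac12.\qquad\qed
\]

\subsection{Proof of Theorem \ref{thm:nec}: Moving cuts along lines}\label{sec:nec}

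By rescaling $J$ we may take $\beta=1$, and we may assume that $E=E_J(w)$ is finite. Let $R_0=4^{503}$ and $Q=3R_0$. Fix an integer $\rho$ so large that Lemma \ref{lem:line} holds with $R=16^\rho>2Q$. For $j\in\Z$, put
\[
a_j=16^j,\qquad S_j=\{g:w(g)\le a_j\},\qquad v_j=a_j/|S_j|.
\]
Then $I(w)\le15\sum_jv_j$. For $T\subset\Gamma$, we write $J(T)=\sum_{g\in T}J(g)$.

\subsubsection{Reduction to good scales}

Call $j$ \emph{flat} if $|S_{j+\rho}|\le2R|S_j|<\infty$. Call it \emph{good} if it is flat and $|S_{j+\rho}|\,J(\Gamma\setminus S_j)<\frac1{10}$.

We always have $v_{j+\rho}\le Rv_j$, and $v_{j+\rho}\le v_j/2$ if $j$ is not flat. The sums $\sum_{j\le n}v_j$ are finite, so summing these inequalities gives
\[
\sum_jv_j\le2R\sum_{j\text{ flat}}v_j.
\]
If $j$ is flat but not good, then $v_j\le20R\,a_jJ(\Gamma\setminus S_j)$. Moreover, $\sum_ja_jJ(\Gamma\setminus S_j)\le2E$. Finally, the numbers $e_j=a_jJ(S_j\setminus S_{j-1})$ satisfy $\sum_je_j\le16E$. So it suffices to prove that
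\begin{equation}\label{eq:goal}
P_m:=\sum_{j\le m}\Big(\frac{v_j\one\{j\text{ good}\}}{15000}-e_j\Big)\le0\qquad\text{for all }m\in\Z.
\end{equation}

A \emph{$j$-path} is a path whose steps $x^{-1}y$ lie in $S_j$. The \emph{$j$-cluster} of $o$ is the set of vertices reached from $o$ by open $j$-paths. If $j$ is good, then with probability at least $\frac9{10}$ every open edge touching the finite set $S_{j+\rho}$ has its step in $S_j$. Since $\theta(1)\ge\frac12$ and $S_j^R\subset S_{j+\rho}$, we get
\begin{equation}\label{eq:escape}
\p\big(\text{the $j$-cluster of $o$ is contained in }S_j^R\big)\le\tfrac35.
\end{equation}
In particular, $S_j$ satisfies the hypotheses of Lemma \ref{lem:line} for every good $j$.

Suppose that \eqref{eq:goal} fails. Since $P_m\to0$ as $m\to-\infty$, there is an $m$ with
\begin{equation}\label{eq:record}
P_m>P_j\qquad\text{for all }j<m.
\end{equation}
This $m$ is good. We fix it for the rest of the proof.

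\subsubsection{Slabs}

Apply Lemma \ref{lem:line} to $S_m$ to obtain $G$, $\tilde S$, $p$ and $F$. For $j\le m$, let $\tilde S_j=\tilde S\cap p^{-1}(S_j)$. Let $|\cdot|_j$ be the word length with respect to $\tilde S_j$, which is infinite outside $\langle\tilde S_j\rangle$. We consider percolation on $G$ in which the edge $\{x,xg\}$ has weight $J(p(g))$ for $g\in\tilde S\setminus\{o\}$. In $G$, a $j$-path is a path with steps in $\tilde S_j$.

If some elements of $\tilde S$ act as reflections, let $g_0$ be one of them with $w(p(g_0))$ minimal, and move the origin of $\R$ to its fixed point. The map $F(x)=x\cdot0$ remains proper. Put
\[
U_j=\max_{g\in\tilde S_j}|F(g)|.
\]
Since $F(xg)=F(x)\pm F(g)$, a step of a $j$-path changes $F$ by at most $U_j$.

There is an element $t_j\in\tilde S_j^2$ that acts as the translation by $U_j$. Indeed, let $g$ attain the maximum. If $g$ acts as a translation, take $g^{\pm1}$. If it acts as a reflection, then $g_0\in\tilde S_j$, and we take $(gg_0)^{\pm1}$.

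Let $j<l\le m$. For $1\le q\le a_l/(2a_j)$ we have $p(t_j^q)\in S_l$. As $p$ is injective on $\tilde S^2$, induction on $q$ shows that $t_j^q\in\tilde S_l$. Hence
\begin{equation}\label{eq:U}
U_l\ge\frac{a_l}{2a_j}U_j.
\end{equation}
In particular $U_{j+1}\ge8U_j$. The numbers $U_j$ take finitely many values, so $U_j=0$ for all sufficiently negative $j$.

If $U_j>0$, define the \emph{slab} $\Sigma_j=\{x\in G:|F(x)|\le U_j\}$, and let $n_j=|\Sigma_j|<\infty$. A \emph{crossing} of a slab is a path whose endpoints lie on opposite sides of the slab and whose other vertices lie in it. Put
\[
T_j=-\log\p(\text{no open $j$-path is a crossing of }\Sigma_j).
\]
If $U_j=0$, put $n_j=T_j=0$. Since $G$ is infinite and $F$ is proper, we have $n_m>0$.

Let $j<l\le m$ and $U_j>0$. The translates $t_j^{3q}\Sigma_j$ with $1\le3q+1\le a_l/(2a_j)$ are disjoint, and by \eqref{eq:U} they lie in $\Sigma_l$. Therefore
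\begin{equation}\label{eq:mono}
\frac{n_j}{a_j}\le6\,\frac{n_l}{a_l}\qquad(j\le l\le m).
\end{equation}

\begin{claim}\label{claim:gain}
Let $j\le m$ be good, with $U_j>0$, and put $\delta_j=n_j/(2500|S_j|)$. Then $T_j\ge\delta_j$. If $j<m$, then also
\[
\p(\text{no open $j$-path is a crossing of }\Sigma_{j+1})\ge e^{-T_j+\delta_j}.
\]
\end{claim}

\begin{proof}
Write $U=U_j$, $t=t_j$ and $W=\{x:|F(x)|\le8U\}$.

\emph{Splitting $W$ into strands.} Let $X=\{g\in\tilde S_j^{R_0}:|F(g)|\le17U\}$. The translates $t^{35q}X$ with $0\le q\le R_0/35$ are disjoint subsets of $\tilde S_j^{3R_0}$. By the injectivity of $p$ and Lemma \ref{lem:line}(i) for $S_j$, this ball has at most $14R_0|S_j|$ elements. Hence $|X|\le500|S_j|$.

Consider the elements $g$ with $|F(g)|\le16U$ and $|g|_j<R_0$. Each of them satisfies $g\tilde S_j\subset X$, and two of these sets are disjoint if the word lengths differ by at least $3$. So one of the $501$ intervals $(4^i,2\cdot4^i]$, $2\le i\le502$, contains none of these word lengths. Call it $(D,2D]$.

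For $x,y\in W$ we have $|F(x^{-1}y)|\le16U$. The relation $|x^{-1}y|_j\le D$ is therefore an equivalence relation on $W$. We call its classes \emph{strands}, and we write $Y(x)$ for the strand of $x$. A $j$-path in $W$ stays in one strand, and each strand has at most $|X|$ elements. So the number $N$ of strands meeting $\Sigma_j$ satisfies
\[
N\ge\frac{n_j}{500|S_j|}=5\delta_j.
\]

\emph{Copying the cheapest strand.} For each of these $N$ strands, consider the event that it contains no open $j$-path that is a crossing of $\Sigma_j$. These events are independent, and their intersection has probability $e^{-T_j}$. So one of them, belonging to a strand $Y_0$, has probability $e^{-\tau}$ with $N\tau\le T_j$. Fix $x_0\in Y_0\cap\Sigma_j$.

For $x$ with $|F(x)|\le5U$, let $\mathcal B(x)$ be the left translate of this event by $\gamma=xx_0^{-1}$. We have
\[
\gamma\Sigma_j=\{|F-F(\gamma)|\le U\}\subset\{|F-F(x)|\le2U\},\qquad\gamma(Y_0\cap\Sigma_j)=Y(x)\cap\gamma\Sigma_j.
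\]
The second identity holds because both sides equal $\{z\in\gamma\Sigma_j:|x^{-1}z|_j\le D\}$. Consequently:
\begin{itemize}
\item $\mathcal B(x)$ has probability $e^{-\tau}$;
\item it depends only on edges with both endpoints in $Y(x)\cap\{|F-F(x)|\le3U\}$;
\item on $\mathcal B(x)$, no open $j$-path in $Y(x)$ joins $\{F<F(x)-2U\}$ to $\{F>F(x)+2U\}$.
\end{itemize}
If $x\in\Sigma_j$, then the two points $xt^{\pm4}$ lie in $Y(x)$, and their $F$-values are $F(x)-4U$ and $F(x)+4U$ in some order. The events $\mathcal B(xt^4)$ and $\mathcal B(xt^{-4})$ are thus independent.

\emph{A lower bound on $\tau$.} On $\mathcal B(t^4)\cap\mathcal B(t^{-4})$, the $j$-cluster of $o$ cannot leave $\{|F|\le6U\}$. It is then contained in $Y(o)\subset\tilde S_j^D$. The map $p$ identifies the weighted $j$-edges touching $\tilde S_j^D$ with those touching $S_j^D$. So \eqref{eq:escape} gives $e^{-2\tau}\le\frac35$. It follows that $\tau\ge\frac15$ and $2-e^{-\tau}\ge e^{1/5}$. In particular, $T_j\ge N/5\ge\delta_j$.

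\emph{Two attempts on each strand.} Let $j<m$. A $j$-path crossing $\Sigma_{j+1}$ has a subpath in $W$ from $\{F<-7U\}$ to $\{F>7U\}$. This subpath lies in one of the $N$ strands. Choose a point $x\in\Sigma_j$ in each of them. If for every chosen $x$ at least one of the events $\mathcal B(xt^{\pm4})$ occurs, then no such subpath is open. By independence, this has probability
\[
\big(2e^{-\tau}-e^{-2\tau}\big)^N\ge e^{-N\tau+N/5}\ge e^{-T_j+\delta_j}.\qedhere
\]
\end{proof}

\subsubsection{Summing over the scales}

Put $\delta_j=0$ if $j$ is not good or if $U_j=0$. For every $j<m$, the probability that no open $j$-path is a crossing of $\Sigma_{j+1}$ is at least $e^{-T_j+\delta_j}$. When $\delta_j=0$ this is immediate, and otherwise it is Claim \ref{claim:gain}. Independently of this event, all edges touching $\Sigma_{j+1}$ with steps in $\tilde S_{j+1}\setminus\tilde S_j$ are closed with probability at least $\exp(-n_{j+1}J(S_{j+1}\setminus S_j))$. Hence
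\[
T_{j+1}\le T_j-\delta_j+n_{j+1}J(S_{j+1}\setminus S_j),
\]
which also holds trivially when $U_{j+1}=0$. We sum over $j<m$ and use $T_m\ge\delta_m$. This gives
\[
\sum_{j\le m}\frac{n_j}{a_j}\cdot\frac{v_j\one\{j\text{ good}\}}{2500}\le\sum_{j\le m}\frac{n_j}{a_j}\,e_j.
\]
Let $s_j=\max_{i\le j}n_i/a_i$. By \eqref{eq:mono}, $s_j/6\le n_j/a_j\le s_j$. Summation by parts now yields
\[
0\ge\sum_{j\le m}s_j(P_j-P_{j-1})=\sum_{j\le m}(s_j-s_{j-1})(P_m-P_{j-1}).
\]
The sequence $s_j$ is non-decreasing, vanishes for very negative $j$, and has $s_m>0$. By \eqref{eq:record}, the right-hand side is positive. This contradiction proves \eqref{eq:goal}, and with it Theorem \ref{thm:nec}. \qed

\subsection{Proof of Proposition \ref{prop:split}: Splitting the kernel}\label{sec:split}

By assumption, $I(w)\le E_J(w)$ for all length functions $w$, and $\sum_ke^{-\psi_k}\le\frac12$. In particular, $\psi_k\ge\log2$ for all $k$. Define the blocks by $k_0=0$ and
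\[
\ell_i=\Big\lfloor13+\min_{k\ge0}\big(\psi_k+\tfrac12|k-k_i|\big)\Big\rfloor,\qquad k_{i+1}=k_i+\ell_i.
\]
Then
\begin{equation}\label{eq:blocks}
\ell_i\ge13,\qquad\ell_{i+1}\le2\ell_i,\qquad\ell_i\le2\psi_k+26\le40\psi_k\ \text{ whenever }|k-k_i|\le\ell_i.
\end{equation}
Also, $\sum_ie^{-\ell_i}\le e^{-12}\sum_ke^{-\psi_k}\sum_{n\in\Z}e^{-|n|/2}\le1$. Put $N_i=2^{k_i}$, and write $i(B)$ for the block of a nonempty finite set $B$. The next lemma is the dual form of the proposition.

\begin{lemma}\label{lem:dual}
Let $\mu$ be a finitely supported nonnegative measure on nonempty finite subsets of $\Gamma$. Put
\[
y_i=\sum_{B:\,i(B)=i}\mu(B),\qquad w_i=\sum_{B:\,i(B)=i}\mu(B)\,d_B,\qquad w=\max_iw_i.
\]
Then $\sum_iy_i\ell_i\le C_1E_J(w)$, where $C_1$ is universal.
\end{lemma}

\begin{proof}
Note that $w$ is a length function, and write $E=E_J(w)$. Call $i$ \emph{dominant} if $y_i>0$ and $2^iy_i\ell_i\ge2^{i'}y_{i'}\ell_{i'}$ for all $i'<i$. Comparing each index with the last dominant index before it gives
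\[
\sum_iy_i\ell_i\le2\sum_{i\text{ dominant}}y_i\ell_i.
\]
By \eqref{eq:blocks}, $y_0\ell_0\le40E_J(w_0)\le40E$. We divide the dominant indices $i\ge1$ into two cases.

\textbf{Case 1:} $V_w(y_i2^k/1000)\le2^k$ for all $k$ with $k_{i-1}\le k<k_i$. Then $2^{-k}r_k(w)\ge y_i/1000$ for these $k$, and there are $\ell_{i-1}\ge\ell_i/2$ of them. By \eqref{eq:radii}, the sum of $y_i\ell_i$ over these indices is at most $4000I(w)\le4000E$.

\textbf{Case 2:} for some $k$ with $k_{i-1}\le k<k_i$, the set $S=\{w\le s\}$, where $s=y_i2^k/1000$, has more than $2^k$ elements. This set is finite, since otherwise \eqref{eq:csc} would give $s\ge y_iN_i/2$. Let $\nu$ be given by Lemma \ref{lem:invariant} with $n=N_{i+1}$.

We have $\sum_g\nu(g)w_i(g)\le s$. By Markov's inequality, the sets $B$ in block $i$ with $\sum_g\nu(g)d_B(g)\le2s/y_i$ have total mass at least $y_i/2$. Since $288s/y_i<2^k<|S|$, Lemma \ref{lem:invariant} shows that each of them satisfies
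\[
|B\triangle B^*|\le288s/y_i\le|B|/2.
\]
So the class of $B^*$ lies between $k_i-1$ and $k_{i+1}$. The function $d_{B^*}$ vanishes on $S$ and is at most $d_B+|B\triangle B^*|$ everywhere. Using \eqref{eq:blocks}, we get
\[
\frac{\ell_i}{40}\le J(\partial B^*)\le\sum_{g\notin S}J(g)\Big(d_B(g)+\frac{288s}{y_i}\Big).
\]
Put $\alpha_i=y_iN_{i-1}/1000$ and $\alpha_i'=y_iN_{i+1}$. Then $\alpha_i\le s\le\alpha_i'$ and $w_i\le\min\{w,\alpha_i'\}$. Integrating the last display over these sets $B$ gives
\begin{equation}\label{eq:case2}
\frac{y_i\ell_i}{80}\le289\sum_gJ(g)\min\{w(g),\alpha_i'\}\,\one\{w(g)>\alpha_i\}.
\end{equation}

If $i'<i$ are dominant, then $y_i\ge4^{-(i-i')}y_{i'}$ by \eqref{eq:blocks}. Since $N_{i+1}\ge2^{13}N_i$, it follows that $\alpha_i'\ge2\alpha_{i'}'$, and that $\alpha_i\ge\alpha_{i'}'$ when $i-i'\ge4$. Fix $g$. The numbers $\alpha_i'\le w(g)$ with $i$ dominant have sum at most $2w(g)$. At most four dominant indices satisfy $\alpha_i<w(g)<\alpha_i'$. By \eqref{eq:case2}, the sum of $y_i\ell_i$ over Case 2 is thus at most $80\cdot289\cdot6\,E$.
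\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:split}]
Let $\mathcal F$ be the set of families of functions $f_i:\Gamma\to[0,1]$, $i\ge0$, with $\sum_if_i\le1$. It is convex, and compact in the product topology. For each nonempty finite set $B$, the function
\[
\Phi_B(f)=C_1\sum_gJ(g)f_{i(B)}(g)d_B(g)-\ell_{i(B)}
\]
is affine. It is continuous because $J$ is summable and $d_B$ is bounded.

Suppose that finitely many of the inequalities $\Phi_B\ge0$ have no common solution in $\mathcal F$. By the separating hyperplane theorem, there is a finitely supported $\mu\ge0$ with
\[
0>\max_{f\in\mathcal F}\sum_B\mu(B)\Phi_B(f)=C_1E_J(w)-\sum_iy_i\ell_i.
\]
This contradicts Lemma \ref{lem:dual}. By compactness, some $f\in\mathcal F$ satisfies all the inequalities. Since $J$ and $d_B$ are symmetric, we may replace $f_i(g)$ by $\frac12(f_i(g)+f_i(g^{-1}))$. The kernels $\lambda^i=300\,C_1f_iJ$ then satisfy \eqref{eq:share}, and their sum is at most $300\,C_1J$.
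\end{proof}

\section{Applications to the Potts model}\label{sec:potts}

Let $q\ge2$ and let $\Lambda\ni o$ be finite. Consider the configurations $\eta\in\{1,\ldots,q\}^\Gamma$ that equal $1$ outside $\Lambda$. The Potts measure $\mu_{\Lambda,\beta}$ gives $\eta$ a probability proportional to
\[
\exp\Big(-\beta\sum_{\{x,y\}}J(x^{-1}y)\one\{\eta_x\ne\eta_y\}\Big).
\]
Let $\beta_c(J,q)$ be the infimum of those $\beta$ for which $\inf_\Lambda\mu_{\Lambda,\beta}(\eta_o=1)>1/q$. The case $q=2$ is the Ising model.

\begin{theorem}
With the constant $C$ of Theorem \ref{thm:main}, every kernel on a countably infinite group satisfies
\[
C^{-1}\,\Xi(J)\le\beta_c(J,q)\le Cq\,\Xi(J).
\]
In particular, the model is magnetized at some positive temperature if and only if $\Xi(J)<\infty$.
\end{theorem}

\begin{proof}
Let $\phi_\Lambda$ be the wired random-cluster measure with cluster weight $q$ and edge parameters $p_e=1-e^{-\beta J_e}$, where $J_e$ is the weight of $e$. We use two standard facts, for which see \cite{ACCN}. First,
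\[
\mu_{\Lambda,\beta}(\eta_o=1)=\tfrac1q+\big(1-\tfrac1q\big)\phi_\Lambda(o\leftrightarrow\Gamma\setminus\Lambda).
\]
Second, $\phi_\Lambda$ lies stochastically between the product measures with parameters $p_e/(p_e+q(1-p_e))$ and $p_e$. Under the smaller measure, $e$ is closed with probability $q/(q-1+e^{\beta J_e})$, which is at most $e^{-\beta J_e/q}$ by convexity. Hence
\[
\theta(\beta/q)\le\inf_\Lambda\phi_\Lambda(o\leftrightarrow\Gamma\setminus\Lambda)\le\theta(\beta).
\]
So $\beta_c(J)\le\beta_c(J,q)\le q\beta_c(J)$, and Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
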